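\documentclass[a4paper]{amsart}
\usepackage{fullpage,amssymb,mathtools,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\begin{document}
\title{Supersingular primes in residue classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
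\begin{abstract}
Let $E$ be an elliptic curve over $\Q$ and $m$ a positive integer. We prove
that $E$ has infinitely many supersingular primes $p$ such that $-p$ is a
square modulo $m$. In particular, infinitely many supersingular primes are
$\equiv-1\pmod{24}$, and infinitely many are inert in any given imaginary
quadratic field. We also prove unconditionally that there are at least
$(\log x)^{2-\varepsilon}$ such primes up to $x$, for all $x$ outside a very
sparse set. Even for $m=1$, this exceeds the bounds of Elkies and Murty,
which assume the Generalised Riemann Hypothesis. The results extend to
curves whose $j$-invariant has a real conjugate.
\end{abstract}

\maketitle

\section{Introduction}
In \cite{Elkies87}, Elkies adapts Euclid's argument to show that every
elliptic curve $E/\Q$ has infinitely many primes of supersingular
reduction. Given a finite list of them, he chooses a prime $\ell$ such that
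every listed prime splits in $\Q(\sqrt{-\ell})$, and evaluates the class
polynomials of discriminants $-\ell$ and $-4\ell$ at the $j$-invariant
$j_E$. Quadratic reciprocity then supplies a supersingular prime that is
not on the list. He later extended the theorem to number fields with a real
embedding \cite{Elkies89}. It is natural to ask which residue classes these
primes occupy, and how many of them there are.

On the first question, Walji \cite{Walji} conjectured an asymptotic for the
supersingular primes that split in a given abelian field, and proved an
asymptotic in each coprime residue class on average over $E$. For an
individual curve some classes are excluded. If $E$ has a rational point of
order $n$ then $n\mid p+1$ for every large supersingular prime $p$, so for
such a curve Elkies' theorem produces primes $\equiv-1\pmod n$. For a
general curve, as far as we know, it has been open even whether infinitely
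many supersingular primes are $\equiv3\pmod4$, or $\equiv2\pmod3$.

On the second question, let $\pi_E(x)$ count the supersingular primes up to
$x$, and write $\log_k$ for the $k$-fold iterated logarithm. When $E$ has
no complex multiplication (CM), Lang and Trotter \cite{Lang-Trotter}
conjectured that $\pi_E(x)\sim c_E\sqrt{x}/\log x$ with $c_E>0$. Assuming
the Generalised Riemann Hypothesis (GRH), Elkies and Murty showed that
$\pi_E(x)\gg\log_2x$, and obtained a bound of roughly $\log x$ along a
sequence of $x$; see \cite{Elkies91,Fouvry-Murty}. Unconditionally, Fouvry
and Murty \cite{Fouvry-Murty} proved that
$\pi_E(x)\ge\log_3x/(\log_4x)^{1+\varepsilon}$ for large $x$, and that
$\pi_E(x)\gg\log_2x$ along a sequence. A recent account is given by Wang
\cite[\S1]{Wang}, and Chen \cite{Chen} has carried the conditional bound
$\log_2x$ over to Shimura curves.

We treat the two questions together, by counting the following primes.
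\begin{definition}\label{def:S}
Let $E$ be an elliptic curve without CM, defined over the number field
$F=\Q(j_E)$, and assume that $F$ has a real embedding. For $m\in\N$, let
$\cS(E,m)$ be the set of primes $p\nmid m$ such that
\begin{itemize}
\item[(i)] $-p$ is a square modulo $m$, and
\item[(ii)] $E$ has good supersingular reduction at a prime of $F$ of norm
$p$.
\end{itemize}
Write $\pi_{E,m}(x)=\#\{p\in\cS(E,m):p\le x\}$.
\end{definition}
\noindent
Throughout the paper $E$ and $m$ are as in this definition. Our first
result is the following.
\begin{theorem}\label{thm:classes}
The set $\cS(E,m)$ is infinite.
\end{theorem}

For a CM curve over $\Q$ the same statement follows from the theorems of
Deuring and Dirichlet. Condition (i) says that $\chi(p)=\chi(-1)$ for every
quadratic character $\chi$ modulo $m$. Thus every elliptic curve over $\Q$
has infinitely many supersingular primes that simultaneously
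\begin{itemize}
\item are congruent to $-1\pmod{24}$;
\item are inert in each of finitely many given imaginary quadratic fields;
\item split completely in a given real multiquadratic field.
\end{itemize}
The last property is the qualitative form of Walji's prediction for those
fields. Since there are curves over $\Q$ with a point of order $3$, and
curves with a point of order $8$, we also see that for $m\mid24$ the class
$-1\bmod m$ is the only one containing infinitely many supersingular primes
for every $E/\Q$.

Next we give a lower bound. For $0<\varepsilon<1$, define the exceptional
set
\[
\cE=\bigl\{x\ge100:\pi_{E,m}(x)<(\log x)^{2-\varepsilon}\bigr\}.
\]
We show that each exception is followed by an enormous interval free of
exceptions.
\begin{theorem}\label{thm:count}
There are constants $C,c>0$, depending only on $E$ and $m$, with the
following properties.
\begin{itemize}
\item[(i)] If $x_0\in\cE$ is sufficiently large then
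\[
\pi_{E,m}(x)\ge(\log x)^{2-\varepsilon}
\quad\text{whenever}\quad
C\varepsilon^{-1}(\log_2x_0)^2\le\log_2x\le\tfrac14\log x_0.
\]
Consequently $\{\log_4x:x\in\cE\}\cap[1,U]$ has measure $O(\log U)$ as
$U\to\infty$, and
\[
\limsup_{x\to\infty}\frac{\log\pi_{E,m}(x)}{\log_2x}\ge2.
\]
\item[(ii)] For all sufficiently large $x$, exceptional or not,
$\pi_{E,m}(x)\ge\exp\bigl(c\sqrt{\log_2x}\bigr)$.
\end{itemize}
\end{theorem}

Theorems~\ref{thm:classes} and \ref{thm:count} rest only on classical
results. The exceptional set can be made smaller using the quasi-Riemann
hypothesis, that is, the statement
\begin{equation}\label{eq:QRH}
\text{there exists $\vartheta<1$ such that no Dirichlet $L$-function
vanishes for $\Re(s)>\vartheta$.}
\end{equation}
A proof of \eqref{eq:QRH} with $\vartheta=\frac78$ is given in the recent
preprint \cite{OpenAI}. We state it as a hypothesis so that the dependence
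is visible.
\begin{theorem}\label{thm:QRH}
Assume \eqref{eq:QRH}. Then, for suitable $C,c>0$, the range in
Theorem~\ref{thm:count}(i) may be widened to
\[
C\varepsilon^{-1}\log_2x_0\log_3x_0\le\log_2x\le\tfrac14\log x_0,
\]
the set $\{\log_3x:x\in\cE\}\cap[1,U]$ has measure $O((\log U)^2)$, and
$\pi_{E,m}(x)\ge(\log x)^{c/\log_3x}$ for all sufficiently large $x$.
\end{theorem}
\noindent
(We do not prove that $\cE$ is bounded, as the Lang--Trotter heuristic
predicts. Also, the method detects only quadratic characters, so it does
not isolate the class $-1\bmod m$ when $m\nmid24$.)

In place of Elkies' prime $\ell$ we use a number $N$ with many prime
factors. By genus theory, the value at $j_E$ of the class polynomial of
discriminant $-4N$ is a norm from $\Q(\sqrt q)$ for every prime $q\mid N$.
If this value is negative, we obtain a supersingular prime $p$ modulo which
\emph{every} such $q$ is a square. That gives the congruence conditions. It
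also means that one prime $q\mid N$ rules out a fixed proportion of the
known supersingular primes, so that $O(\log k)$ factors rule out $k$ of
them. Finally, each remaining $p$ can arise only for those $N$ represented
by one of a bounded number of binary quadratic forms of determinant
$\gg p$, so many different $p$ must arise.

Several of these ingredients have precedents. The principle that a shortage
of small supersingular primes forces many large ones is due to Elkies and
Murty \cite{Elkies91}, and Kaneko \cite{Kaneko} showed that a large prime
cannot serve two small discriminants. Discriminants with two odd prime
factors occur in Jao's version \cite{Jao} of Elkies' argument. The genus
conditions for a class polynomial to have a root in $\Z_p$ or $\F_p$ are
studied in \cite{Fiori,Chen-Xue}, and the binary forms attached to
supersingular curves over $\F_p$ in \cite{XZDQ}. Auxiliary moduli built
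from small non-residues are used in Euclid-type arguments by Booker
\cite{Booker} and, with the primes confined to a progression, by Booker and
Simon \cite{Booker-Simon}. There the modulus itself must have $k$
prescribed symbols, and it has up to $k$ prime factors.

\subsection{Outline}
The argument is arranged in four parts.
\begin{itemize}
\item Section~\ref{sec:unconditional} constructs a short product of primes
that contains a non-residue modulo each member of a given set of primes
(Theorem~\ref{thm:cover}).
\item Section~\ref{sec:QRH} makes this product smaller under
\eqref{eq:QRH}. It is needed only for Theorem~\ref{thm:QRH}.
\item Section~\ref{sec:class} studies the sign, size and prime factors of
the values of class polynomials at $j_E$.
\item Section~\ref{sec:proof} deduces
Theorems~\ref{thm:classes}--\ref{thm:QRH}.
\end{itemize}

\section{Unconditional estimates for non-residues}\label{sec:unconditional}
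The letters $p,q,\ell$ always denote primes, and $\omega(n)$ is the number
of distinct prime factors of $n$. Let $\cP$ be a non-empty finite set of
odd primes. We say that a squarefree number $M$ \emph{covers} $\cP$ if all
prime factors of $M$ are $\equiv1\pmod4$ and, for each $p\in\cP$, at least
one $q\mid M$ satisfies $\leg{q}{p}=-1$. Our aim is to find a small
covering number. Implied constants in this section are absolute.

Write $\chi_p=\leg{\cdot}{p}$, and let $\chi_4$ be the non-principal
character modulo $4$. For $q\nmid2p$ we have
\begin{equation}\label{eq:detect}
\frac{1+\chi_4(q)-\chi_p(q)-\chi_4\chi_p(q)}4=
\begin{cases}
1&\text{if }q\equiv1\pmod4\text{ and }\leg{q}{p}=-1,\\
0&\text{otherwise}.
\end{cases}
\end{equation}
The characters that depend on $p$ appear with a minus sign, so upper bounds
for their sums will suffice.

\begin{lemma}\label{lem:nonresidue}
There is a constant $C_0$ with the following property. If $Y\ge\max\cP$,
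then there is a prime $q\equiv1\pmod4$ with $Y<q\le Y^{C_0}$ such that
$\leg{q}{p}=-1$ for at least $\frac15\#\cP$ of the primes $p\in\cP$.
\end{lemma}
\begin{proof}
Let $T=b\log Y$, where $b\ge1$ is a large constant, and put
$\sigma=1+1/T$ and $\lambda(q)=q^{-\sigma}\log q$. By Mertens' estimate and
partial summation,
\begin{equation}\label{eq:tail}
\sum_{q>z}\lambda(q)=Tz^{-1/T}+O(1)\quad\text{for all }z\ge1.
\end{equation}
For a real primitive character $\chi$ of conductor between $3$ and $4Y$,
the partial fraction expansion of $L'/L$ \cite[Chapter~14]{Davenport} gives
the one-sided bound
\[
\sum_q\chi(q)\lambda(q)=-\frac{L'}{L}(\sigma,\chi)+O(1)\le O(\log Y).
\]
For $\chi=\chi_4$ the sum is $O(1)$. Hence, by \eqref{eq:detect}, for each
$p\in\cP$ we have
\[
\sum_{\substack{q\equiv1\ (\mathrm{mod}\ 4)\\\chi_p(q)=-1}}\lambda(q)
\ge\frac T4-O(\log Y).
\]
The primes $q\le Y$ contribute $O(\log Y)$ to this sum, and by
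\eqref{eq:tail} the primes $q>e^{4T}$ contribute at most $e^{-4}T+O(1)$.
Since $\frac14-e^{-4}>\frac15$ and $\sum_q\lambda(q)=T+O(1)$, we may fix
$b$ so large that
\[
\sum_{\substack{Y<q\le Y^{4b}\\q\equiv1\ (\mathrm{mod}\ 4),\ \chi_p(q)=-1}}
\lambda(q)\ge\frac15\sum_q\lambda(q).
\]
Summing over $p\in\cP$ and exchanging the order of summation proves the
lemma with $C_0=4b$.
\end{proof}

\begin{theorem}\label{thm:cover}
If $Y\ge\max\cP$, then $\cP$ is covered by a number $M$ such that
$\omega(M)\le1+5\log\#\cP$ and $\log Y<q\le Y^{C_0}$ for every $q\mid M$.
\end{theorem}
\begin{proof}
Choose $q$ by Lemma~\ref{lem:nonresidue}, discard the $p$ with
$\leg{q}{p}=-1$, and repeat with the remaining set until it is empty. No
$q$ is chosen twice, since it is not a non-residue modulo any prime that
survives it. After $r$ steps at most $(4/5)^r\#\cP$ primes remain. As
$\log\frac54>\frac15$, there are at most $1+5\log\#\cP$ steps. Let $M$ be
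the product of the chosen primes.
\end{proof}

\section{Estimates from a zero-free half-plane}\label{sec:QRH}
Under \eqref{eq:QRH}, the primes in Theorem~\ref{thm:cover} can be bounded
by a power of $\log Y$.
\begin{theorem}\label{thm:coverQRH}
Assume \eqref{eq:QRH}. There is a constant $C_1$ such that, if
$Y\ge\max\cP$ and $Y$ is sufficiently large, then $\cP$ is covered by a
number $M$ with $\omega(M)\le1+5\log\#\cP$ and
$\log Y<q\le(\log Y)^{C_1}$ for every $q\mid M$.
\end{theorem}
\begin{proof}
Let $\chi$ be a primitive character of conductor between $3$ and $4Y$. By
\eqref{eq:QRH} and the functional equation, the non-trivial zeros of
$L(s,\chi)$ have real part in $[1-\vartheta,\vartheta]$. The explicit
formula \cite[Chapters~19 and 20]{Davenport}, truncated at height $z$,
therefore gives
\[
\sum_{q\le z}\chi(q)\log q\ll_\vartheta z^\vartheta(\log Yz)^2
\quad\text{for }z\ge2.
\]
Take $z=(\log Y)^{C_1}$ with $C_1=3/(1-\vartheta)$, so that the right-hand
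side is $O_\vartheta(z/\log Y)$. By \eqref{eq:detect} and the prime number
theorem,
\[
\sum_{\substack{\log Y<q\le z\\q\equiv1\ (\mathrm{mod}\ 4),\ \chi_p(q)=-1}}
\log q=\bigl(\tfrac14+o(1)\bigr)z\ge\frac15\sum_{q\le z}\log q
\]
for large $Y$, uniformly for odd $p\le Y$. Summing over $p$, we obtain
Lemma~\ref{lem:nonresidue} with the range $\log Y<q\le z$. The iteration in
the proof of Theorem~\ref{thm:cover} now produces $M$.
\end{proof}

\section{Results on class polynomials}\label{sec:class}
From now on implied constants may depend on $E$ and $m$. Call $N$
\emph{admissible} if $N=8n$ or $N=16n$, where $n\in\N$ is odd, squarefree
and divisible by $7$. The ratio of two distinct admissible numbers is never
a rational square.

We recall some facts from the theory of complex multiplication
\cite[\S\S7, 9, 11, 13]{Cox}. Let $H_N\in\Z[X]$ be the minimal polynomial
of the real algebraic integer $j_N=j(\sqrt{-N})$. Its roots are the values
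$j(\tau)$ for which the primitive integral quadratic equation of $\tau$ has
discriminant $-4N$. They lie in the ring class field
$L_N=\Q(\sqrt{-N},j_N)$, which is Galois over $\Q$ and unramified outside
$2N$. Every element of $\Gal(L_N/\Q)$ that moves $\sqrt{-N}$ has order $2$.
A prime $\ell\nmid2N$ splits completely in $L_N$ if and only if
$\ell=u^2+Nv^2$ with $u,v\in\Z$.

Let $P\in\Q[X]$ be the monic minimal polynomial of $j_E$, and set
\[
R(N)=\prod_{P(\xi)=0}H_N(\xi).
\]
This rational number is non-zero since $E$ has no CM. When $F=\Q$ it is
simply $H_N(j_E)$.

\begin{lemma}\label{lem:norm}
If $N$ is admissible then $R(N)=\prod_{H_N(\theta)=0}P(\theta)$, and $R(N)$
is a norm from $\Q(\sqrt q)$ for every $q\mid N$.
\end{lemma}
\begin{proof}
Suppose that $\ell\nmid2N$ splits completely in $L_N$. Then
$\ell=u^2+Nv^2$, so $\ell\equiv1\pmod8$ and $\ell$ is a square modulo every
odd $q\mid N$. By quadratic reciprocity, $\ell$ splits in $\Q(\sqrt q)$ for
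every $q\mid N$. Hence $\sqrt q\in L_N$ by \cite[Theorem~8.19]{Cox}, and so
$\sqrt q\in L_N\cap\R=\Q(j_N)$. In particular $\deg H_N$ is even, which
gives the stated formula for $R(N)$. Thus $R(N)$ is the norm of $P(j_N)$
from $\Q(j_N)$ to $\Q$, and we conclude by transitivity of the norm.
\end{proof}

Let $m_0$ be the product of the odd primes dividing $7m$.
\begin{lemma}\label{lem:sign}
There exist $\kappa\in\{3,4\}$, $\rho_2>\rho_1>0$ and $z_0>m_0$ with the
following property. Suppose that $A\in\N$, that $\ell$ is a prime with
$\rho_1<\ell/A<\rho_2$, and that $A\ell$ is squarefree with all prime
factors greater than $z_0$. Then $N=2^\kappa m_0A\ell$ is admissible and
$R(N)<0$.
\end{lemma}
\begin{proof}
As $t$ runs over $(1,\infty)$, the function $j(it)$ increases from $1728$
to $\infty$, and $j(\frac{1+it}2)$ decreases from $1728$ to $-\infty$. We
first locate the real roots of $H_N$ for admissible $N$. They differ from
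$1728$, and their parameters satisfy $t^2=c/a$ for coprime positive
integers $a<c$. The primitive equation of $\tau=it$ is $a\tau^2+c=0$, so
$j(it)$ is a root precisely when $ac=N$. The point $\tau=\frac{1+it}2$
satisfies
\[
4a\tau^2-4a\tau+(a+c)=0,
\]
which has discriminant $-16ac$ and content $g=(4,a+c)$. So $j(\tau)$ is a
root precisely when $4ac=g^2N$. If $g>1$ then $ac$ is odd, which is
incompatible with $8\mid N$. If $ac=N/4$ then $a+c$ is odd and $g=1$. Hence
the condition in this case is $ac=N/4$.

For each real root $\xi$ of $P$, let $t_\xi>1$ be its parameter, and put
$\delta_\xi=1$ if $\xi>1728$ and $\delta_\xi=4$ if $\xi<1728$. The sign of
$H_N(\xi)$ is determined by the parity of the number of real roots of $H_N$
above $\xi$. The number of roots above $1728$ is $2^{\omega(N)-1}$, which
is even. In both cases, therefore, $H_N(\xi)$ has sign $(-1)^{\nu_\xi}$,
where $\nu_\xi$ counts the unordered coprime factorisations
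\begin{equation}\label{eq:nu}
N/\delta_\xi=ac\quad\text{with}\quad t_\xi^{-2}<c/a<t_\xi^2.
\end{equation}
The non-real roots of $P$ contribute a positive factor to $R(N)$, so it
suffices to make $\sum_\xi\nu_\xi$ odd.

For $\kappa\in\{3,4\}$ and $\rho>0$, consider the step function
\[
f_\kappa(\rho)=\sum_{\xi}\#\bigl\{(a_0,c_0)\in\N^2:
a_0c_0=2^\kappa m_0/\delta_\xi,\ \gcd(a_0,c_0)=1,\
t_\xi^{-2}<\rho c_0/a_0<t_\xi^2\bigr\}.
\]
We record its jumps in the group ring $\F_2[\R_{>0}]$, which is an integral
domain because the multiplicative group $\R_{>0}$ is ordered. Write
$\br{u}=[u]+[u^{-1}]$, and put
\[
V=\sum_{\xi>1728}\br{t_\xi^2},\qquad W=\sum_{\xi<1728}\br{t_\xi^2}.
\]
The parity of $f_\kappa$ changes across $\rho$ exactly when $[\rho]$ has
non-zero coefficient in
\[
J_\kappa=\bigl(V\br{2^\kappa}+W\br{2^{\kappa-2}}\bigr)\prod_{q\mid m_0}\br{q}.
\]
Since $P$ has a real root, and the $t_\xi$ within each sum are distinct,
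$V$ and $W$ are not both zero. Moreover
\[
\br{8}\br{4}-\br{2}\br{16}=\br{2}+\br{8}\ne0,
\]
so $J_3$ and $J_4$ are not both zero. Choose $\kappa$ with $J_\kappa\ne0$.
Then $f_\kappa$ is odd on some interval $(\rho_1,\rho_2)$ with
$0<\rho_1<\rho_2<\infty$.

Finally, choose $z_0>m_0$ such that $\rho_1z_0^2>2^\kappa m_0t_\xi^2$ for
every $\xi$, and let $N$ be as in the statement. It is clearly admissible.
Order each factorisation in \eqref{eq:nu} so that $\ell\mid c$. Then
$c=c_0d\ell$ and $a=a_0A/d$, where $d\mid A$ and
$a_0c_0=2^\kappa m_0/\delta_\xi$, and
\[
\frac ca=\frac{\ell}{A}\cdot\frac{c_0}{a_0}\cdot d^2.
\]
If $d>1$ then $d>z_0$, and this ratio exceeds $t_\xi^2$. Thus only $d=1$
contributes, and $\sum_\xi\nu_\xi=f_\kappa(\ell/A)$ is odd.
\end{proof}

The next estimate is standard; compare \cite[Lemma~5]{Fouvry-Murty}.
\begin{lemma}\label{lem:size}
If $N$ is admissible and $v_p(R(N))>0$, then $\log p\ll\sqrt N(\log N)^2$.
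\end{lemma}
\begin{proof}
Choose $u\in\N$ with $uP\in\Z[X]$. Then $\prod_{H_N(\theta)=0}uP(\theta)$
is a non-zero integer divisible by $p$. The roots $\theta=j(\tau)$
correspond to the reduced primitive forms $(a,b,c)$ of discriminant $-4N$,
with $\Im\tau=\sqrt N/a\ge\sqrt3/2$. From the Fourier expansion of $j$ we
get $\log|uP(\theta)|\le O(\sqrt N/a)$. For a given $a$, the form is
determined by the solution $b/2$ of $y^2\equiv-N\pmod a$. There are
$O(2^{\omega(a)})$ solutions, since the odd part of $N$ is squarefree and
$v_2(N)\le4$. Therefore
\[
\log p\ll\sqrt N\sum_{a\le2\sqrt N}\frac{2^{\omega(a)}}a\ll\sqrt N(\log N)^2.
\qedhere
\]
\end{proof}

For an element $w\ne0,1728$ of any field, the curve
\[
E_w:\quad y^2+xy=x^3-\frac{36}{w-1728}x-\frac1{w-1728}
\]
has discriminant $w^2/(w-1728)^3$ and $j$-invariant $w$
\cite[proof of Proposition~III.1.4]{Silverman1}. When $w\in\F_p$, let
$\phi$ be the $p$-power Frobenius endomorphism of $E_w$, and define
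\[
\Lambda_w=\bigl\{\alpha\in\End_{\overline{\F}_p}(E_w):\alpha\phi=-\phi\alpha\bigr\}.
\]
If $\Lambda_w\ne0$ then the endomorphism ring is non-commutative. In that
case $E_w$ is supersingular, and the ring is an order in a definite
quaternion algebra, with the degree as reduced norm
\cite[Corollary~III.9.4 and Theorem~V.3.1]{Silverman1}.

\begin{lemma}\label{lem:lattice}
Let $w\in\F_p\setminus\{0,1728\}$, let $M$ be squarefree, and let $X\ge1$.
The number of admissible $N\le X$ such that $M\mid N$ and $N=\deg\alpha$
for some $\alpha\in\Lambda_w$ is
\[
\ll2^{\omega(M)}\left(1+\frac{X}{M\sqrt p}\right),
\]
with an absolute implied constant.
\end{lemma}
\begin{proof}
We may assume that $\Lambda_w\ne0$. If $\alpha\in\Lambda_w$ is non-zero
then $\phi$ is conjugate to $-\phi$ and $\alpha$ to $-\alpha$, so both have
trace $0$. In particular $\phi^2=-p$. For $\alpha,\beta\in\Lambda_w$, the
product $\alpha\beta$ commutes with $\phi$, so it is an integral element of
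the maximal subfield $\Q(\phi)$. Thus
\[
\alpha\beta=\tfrac12(r+s\phi)\quad\text{with }r,s\in\Z.
\]
Since $\Lambda_w$ is also stable under multiplication by $\phi$, it has
rank $2$. We view it as a lattice in the Euclidean plane, with
$|\alpha|^2=\deg\alpha$. Taking the trace and the norm of $\alpha\beta$, we
find
\begin{equation}\label{eq:gram}
\deg(\alpha+\beta)-\deg\alpha-\deg\beta=-r,\qquad
4\deg\alpha\deg\beta-r^2=ps^2.
\end{equation}
So the parallelogram spanned by $\alpha$ and $\beta$ has area
$\frac12|s|\sqrt p$.

For each $q\mid M$, the zeros of the quadratic form $\deg$ on
$\Lambda_w/q\Lambda_w$ form a union of at most two subspaces. Hence
$\{\alpha\in\Lambda_w:M\mid\deg\alpha\}$ is a union of at most
$2^{\omega(M)}$ sublattices of finite index. Let $\Lambda'$ be one of them,
with basis $\alpha,\beta$. By \eqref{eq:gram} we have $M\mid r$, so
$M^2\mid ps^2$, and hence $M\mid s$. Since $s\ne0$, the covolume $\Delta$
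of $\Lambda'$ is at least $\frac12M\sqrt p$.

Suppose that $\Lambda'$ contains elements $\alpha_1,\ldots,\alpha_k$ whose
degrees are distinct admissible numbers $\le X$. No two of them are
proportional, since the ratios of their degrees are not squares. If $k\ge2$,
order the $2k$ points $\pm\alpha_i$ by angle. Consecutive points and the
origin span $2k$ triangles with disjoint interiors, each of area at least
$\Delta/2$, inside the disc of radius $\sqrt X$. Thus in every case
$k\ll1+X/\Delta$. Summing over $\Lambda'$ proves the lemma.
\end{proof}

Let $\cB$ be the finite set of primes that divide $42m$, the denominator of
a coefficient of $P$, or the numerator of $P(0)P(1728)\Disc(P)$, or that
lie below a prime of bad reduction of $E$.

\begin{proposition}\label{prop:prime}
Let $N$ be an admissible multiple of $m_0$ with $R(N)<0$. Then there is a
prime $p\equiv3\pmod4$ such that
\begin{equation}\label{eq:genus}
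\leg{q}{p}=1\quad\text{for every }q\mid N\text{ with }q\ne p.
\end{equation}
It can be chosen so that, if $p\notin\cB$ and $p\nmid N$, then also
\begin{itemize}
\item[(i)] $\log p\ll\sqrt N(\log N)^2$;
\item[(ii)] $P$ has a root $w\in\F_p\setminus\{0,1728\}$ for which
$\Lambda_w$ contains an element of degree $N$;
\item[(iii)] $p\in\cS(E,m)$.
\end{itemize}
\end{proposition}
\begin{proof}
Write $R=R(N)$, and let $(\cdot,\cdot)_v$ be the Hilbert symbol at a place
$v$ of $\Q$. By Lemma~\ref{lem:norm}, $(R,q)_v=1$ for all $v$ and all
$q\mid N$. Since $7\mid N$ and $-7$ is a square in $\Q_2$, we have
\[
(R,-1)_2=(R,7)_2(R,-7)_2=1.
\]
On the other hand $(R,-1)_\infty=-1$. By Hilbert reciprocity there is an
odd $p$ with $(R,-1)_p=-1$, which means that $p\equiv3\pmod4$ and $v_p(R)$
is odd. For $q\mid N$ with $q\ne p$ we then have
$\leg{q}{p}=(R,q)_p=1$, and this is \eqref{eq:genus}.

Now assume that $p\notin\cB$ and $p\nmid N$. Then $P\in\Z_p[X]$, so
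$v_p(R)>0$, and (i) follows from Lemma~\ref{lem:size}.

By \eqref{eq:genus} we have $\leg{-N}{p}=-1$. Hence $p$ is unramified in
$L_N$ with Frobenius of order $2$, and $H_N$ splits over the unramified
quadratic extension of $\Q_p$. Two roots $\theta\ne\theta'$ that are
conjugate over $\Q_p$ contribute to $R$ a factor $P(\theta)P(\theta')$ of
even valuation. As $v_p(R)$ is odd, $H_N$ must have a root $\theta\in\Z_p$
with $p\mid P(\theta)$. Its residue $w\in\F_p$ is a root of $P$, and
$w\ne0,1728$ because $p\notin\cB$.

The curve $E_\theta/\Q_p$ has good reduction $E_w$, and has CM by
$\Z[\sqrt{-N}]$ over $\overline{\Q}_p$. Let $\alpha$ be the endomorphism
that multiplies the invariant differential by $\sqrt{-N}$; it has degree
$N$. If $\sigma\in\Gal(\overline{\Q}_p/\Q_p)$ lifts Frobenius then
$\sigma(\sqrt{-N})=-\sqrt{-N}$. In characteristic $0$ an endomorphism is
determined by its action on the differential, so $\alpha^\sigma=-\alpha$.
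Reducing modulo $p$, we obtain
\[
\phi\,\overline{\alpha}=\overline{\alpha^\sigma}\,\phi=-\overline{\alpha}\,\phi,
\]
so $\overline\alpha\in\Lambda_w$. Reduction preserves degrees
\cite[Proposition~II.4.4]{Silverman2}, which proves (ii).

In particular $E_w$ is supersingular. Since $p\notin\cB$, the root $w$
determines a prime $\pp$ of $F$ of norm $p$ with $j_E\equiv w\pmod\pp$, and
$E$ has good supersingular reduction at $\pp$. Finally, \eqref{eq:genus}
with $q=2$ gives $-p\equiv1\pmod8$, and for odd $q\mid m$ it gives
$\leg{-p}{q}=\leg{q}{p}=1$. By Hensel's lemma and the Chinese Remainder
Theorem, $-p$ is a square modulo $m$. This proves (iii).
\end{proof}

\section{Proof of main results}\label{sec:proof}
Write $\cS=\cS(E,m)$, and fix $\kappa,\rho_1,\rho_2,z_0$ as in
Lemma~\ref{lem:sign}. The following lemma is the Euclidean step.

\begin{lemma}\label{lem:euclid}
Let $\cP$ be a finite set of odd primes containing $\cB\setminus\{2\}$, and
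let $M$ cover $\cP$ and have all prime factors greater than $z_0$. Let
\begin{equation}\label{eq:N}
N=2^\kappa m_0M\ell_1\ell_2,\qquad\rho_1<\frac{\ell_2}{M\ell_1}<\rho_2,
\end{equation}
where $\ell_1,\ell_2>M$ are distinct primes $\equiv1\pmod4$. Then there is
an odd prime $p\notin\cP$ satisfying (i)--(iii) of
Proposition~\ref{prop:prime}.
\end{lemma}
\begin{proof}
As $\cP$ is non-empty, we have $M>z_0$. Lemma~\ref{lem:sign}, with
$A=M\ell_1$ and $\ell=\ell_2$, shows that $N$ is admissible and $R(N)<0$.
Let $p\equiv3\pmod4$ be the prime given by Proposition~\ref{prop:prime}. It
does not divide $M\ell_1\ell_2$, whose prime factors are $\equiv1\pmod4$.
So $\leg{q}{p}=1$ for every $q\mid M$, and since $M$ covers $\cP$, we have
$p\notin\cP$. In particular $p\notin\cB$ and $p\nmid2m_0$. Thus $p\nmid N$,
and (i)--(iii) hold.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classes}]
Suppose that $\cS$ is finite, and let $\cP=(\cS\cup\cB)\setminus\{2\}$.
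Applying Theorem~\ref{thm:cover} with $Y\ge\max\cP$ and $\log Y>z_0$, we
obtain a number $M$ as in Lemma~\ref{lem:euclid}. Suitable primes
$\ell_1,\ell_2$ exist by the prime number theorem for the progression
$1\bmod4$. The lemma then gives an odd prime in $\cS\setminus\cP$, which is
impossible.
\end{proof}

The quantitative results come from a single inequality.
\begin{proposition}\label{prop:main}
Let $g(K)=\log K$ in general, or $g(K)=\log\log K$ if \eqref{eq:QRH} is
assumed. There is a constant $C_2\ge1$ such that, for all sufficiently
large $x$,
\[
\pi_{E,m}(x)\ge(\log x)^2K^{-C_2g(K)},
\quad\text{where}\quad
K=\pi_{E,m}\bigl((\log x)^4\bigr)+\log_2x.
\]
\end{proposition}
\begin{proof}
Set
\[
X=\frac{(\log x)^2}{(\log_2x)^5},\qquad y=(\log x)^4,\qquad Y=K^{16}.
\]
Let $\cP$ consist of the odd primes in $\cB$ together with the odd primes
$p\in\cS$ satisfying $p\le\min(y,Y)$. Since $K\ge\log_2x$, for large $x$ we
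have $\#\cP\le K$, $\max\cP\le Y$ and $\log Y>z_0$. By
Theorem~\ref{thm:cover}, or Theorem~\ref{thm:coverQRH} under
\eqref{eq:QRH}, $\cP$ is covered by a number $M$ whose prime factors exceed
$z_0$, with
\begin{equation}\label{eq:M}
2^{\omega(M)}\le2K^4,\qquad M\le K^{O(g(K))}.
\end{equation}
If $M>X^{1/5}$ then, for a suitable $C_2$, we have
$K^{C_2g(K)}\ge M^{10}\ge(\log x)^2$. The claim then follows from
$\pi_{E,m}(x)\ge1$, which holds by Theorem~\ref{thm:classes}. So we may
assume that $M\le X^{1/5}$.

Define $Z>0$ by $2^\kappa m_0\rho_2(2MZ)^2=X$, so that
$Z\asymp\sqrt X/M\ge X^{3/10}$. Consider the numbers $N$ in \eqref{eq:N}
with $Z<\ell_1\le2Z$. They are all at most $X$, and the condition
$\ell_1,\ell_2>M$ is automatic for large $x$. By the prime number theorem
for $1\bmod4$, there are $\gg Z/\log X$ choices of $\ell_1$, and for each
of them $\gg MZ/\log X$ choices of $\ell_2$. Each $N$ arises at most twice,
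and $\log X\le2K$. Hence the number of such $N$ is
\begin{equation}\label{eq:many}
\gg\frac{MZ^2}{(\log X)^2}\gg\frac{X}{MK^2}.
\end{equation}

To each $N$ assign an odd prime $p\in\cS\setminus\cP$ by
Lemma~\ref{lem:euclid}. Since $\sqrt X(\log X)^2=o(\log x)$,
Proposition~\ref{prop:prime}(i) shows that $p\le x$. The polynomial $P$ has
at most $[F:\Q]$ roots modulo $p$. So by Proposition~\ref{prop:prime}(ii),
Lemma~\ref{lem:lattice} and \eqref{eq:M}, a given $p$ is assigned to
\[
\ll K^4\left(1+\frac X{M\sqrt p}\right)
\]
values of $N$. If $p>y$ then $\sqrt p>X$, and this is $O(K^4)$. At most $K$
of the assigned primes satisfy $p\le y$, and each of those exceeds
$Y=K^{16}$ because it is not in $\cP$. Comparing with \eqref{eq:many}, we
obtain
\[
\frac X{MK^2}\ll K^4\pi_{E,m}(x)+K\cdot K^4\cdot\frac{X}{MK^8}
=K^4\pi_{E,m}(x)+\frac X{MK^3}.
\]
As $K\to\infty$ with $x$, the last term can be absorbed on the left.
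Therefore
\[
\pi_{E,m}(x)\gg\frac X{MK^6}\ge\frac{(\log x)^2}{MK^{11}},
\]
and the proposition follows from \eqref{eq:M}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
We use Proposition~\ref{prop:main} with $g(K)=\log K$. Let $x_0\in\cE$ be
large, and suppose that $x\ge x_0$ and $\log_2x\le\frac14\log x_0$. Then
$(\log x)^4\le x_0$, so
\begin{equation}\label{eq:K}
K\le\pi_{E,m}(x_0)+\log_2x\le(\log x_0)^3.
\end{equation}
Hence
\[
\pi_{E,m}(x)\ge(\log x)^2\exp\bigl(-9C_2(\log_2x_0)^2\bigr).
\]
This is at least $(\log x)^{2-\varepsilon}$ when
$\log_2x\ge9C_2\varepsilon^{-1}(\log_2x_0)^2$, a condition that also
ensures $x\ge x_0$. So the first assertion of (i) holds with $C=9C_2$.

Write $u=\log_4x$ and $u_0=\log_4x_0$. For large $x_0$, the range just
obtained contains $u_0+2\le u\le2u_0$. Thus, for large $U$, any two
elements of $\{\log_4x:x\in\cE\}\cap[U,2U]$ differ by less than $2$.
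Summing over dyadic intervals gives the bound $O(\log U)$ for the measure.
In particular the complement of $\cE$ is unbounded for every $\varepsilon$,
which gives the statement about the limit superior.

For (ii), let $x$ be large and put $K_0=\exp\sqrt{(\log_2x)/C_2}$. If
$K\le K_0$ then Proposition~\ref{prop:main} gives
$\pi_{E,m}(x)\ge\log x$. Otherwise
\[
\pi_{E,m}(x)\ge\pi_{E,m}\bigl((\log x)^4\bigr)=K-\log_2x\ge\tfrac12K_0.
\]
In either case (ii) holds for any fixed $c<C_2^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:QRH}]
Now take $g(K)=\log\log K$. For $x_0$ and $x$ as in \eqref{eq:K},
Proposition~\ref{prop:main} gives
\[
\pi_{E,m}(x)\ge(\log x)^2\exp\bigl(-4C_2\log_2x_0\log_3x_0\bigr),
\]
which yields the wider range with $C=4C_2$. Writing $u=\log_3x$ and
$u_0=\log_3x_0$, this range contains $u_0+2\log u_0\le u\le2u_0$ for large
$x_0$. Hence $\{\log_3x:x\in\cE\}\cap[U,2U]$ has diameter $O(\log U)$, and
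dyadic summation gives the measure $O((\log U)^2)$.

Finally, let $x$ be large and put $K_0=(\log x)^{1/(C_2\log_3x)}$. If
$K\le K_0$ then $g(K)\le\log_3x$, so $K^{C_2g(K)}\le\log x$ and
$\pi_{E,m}(x)\ge\log x$. Otherwise $\pi_{E,m}(x)\ge K-\log_2x\ge\frac12K_0$.
The last assertion therefore holds for any fixed $c<1/C_2$.
\end{proof}

\end{document}
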